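\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title[Shallow water limit with a moving shoreline]{On the shallow water limit of the non-homogeneous Navier-Stokes system with a moving shoreline}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the Saint-Venant and Green-Naghdi equations in the presence of dry zones and of a moving shoreline, in one and two horizontal dimensions. The error estimates hold as long as the solution of the model is regular, and have the same order in the shallowness parameter as those known for positive depth. They apply to every finite energy weak solution of the non-homogeneous Navier-Stokes system with Navier friction at large Reynolds number, and to inviscid water waves as long as these exist. In a range of large Reynolds numbers, we also derive Ritter's solution of the planar dam-break problem on a dry bed.
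\end{abstract}
\maketitle

\section{Introduction}

This paper deals with a thin layer of water moving under gravity over a bottom which it covers only in part. The water and the medium above it are described as one incompressible fluid of variable density:
\begin{equation}\label{NS}
\left\{
\begin{array}{l}
\partial_t(\rho u)+\dv(\rho u\otimes u)-\nu\Delta u+\nabla\pi=-\ep^{-1}\rho\,\mathbf e_z,\\
\dv u=0,\\
\partial_t\rho+\dv(\rho u)=0
\end{array}
\right.\qquad\text{in }\Omega\times(0,T).
\end{equation}
Points are written $(x,z)\in\X\times\R$, where $\X=\R^d$ or $\mathbb T^d$ and $d\in\{1,2\}$. The unit of length is the wavelength, and the unit of velocity is the speed of long waves. Thus $\ep$ is the ratio of depth to wavelength, and $\ep/\nu$ is the Reynolds number based on the depth. We write
\[
\rho=\delta+(1-\delta)\theta,
\]
where $\theta\in[0,1]$ is the volume fraction of water and $\delta\in[0,\frac12]$ is the density of air. The case of vacuum is $\delta=0$.

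The bottom is the graph $z=\ep b(x)$, where $b$ is smooth and bounded with all its derivatives. We fix a closed ball $K\subset\R^d$, or $K=\X$ in the periodic case. The container $\Omega$ may be any smooth bounded domain such that
\begin{equation}\label{container}
\{x\in K,\ \ep b(x)<z<1\}\subset\Omega\subset\{z>\ep b(x)\}.
\end{equation}
We impose Navier's law with friction coefficient $\alpha\ge0$, and prescribe the initial state:
\begin{equation}\label{BC}
\left\{
\begin{array}{ll}
u\cdot n=0,\quad [D(u)n+\alpha u]_{tan}=0&\text{on }\partial\Omega\times(0,T),\\
\theta(0)=\theta_0,\quad(\rho u)(0)=\rho_0u_0&\text{in }\Omega.
\end{array}
\right.
\end{equation}
Here $n$ is the outer normal and $D(u)$ is the symmetric part of $\nabla u$.

We want to describe, as $\ep\to0$, the depth and the discharge
\[
H_\ep(t,x)=\frac1\ep\int\theta\,dz,\qquad Q_\ep(t,x)=\frac1\ep\int\theta u^x\,dz,
\]
where $u^x$ is the horizontal velocity and the integrals run over the vertical section of $\Omega$. Formally, $(H_\ep,Q_\ep)$ tends to $(h,hv)$, where $(h,v)$ solves, in the wet region $\{h>0\}$, the Saint-Venant (or nonlinear shallow water) equations
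\begin{equation}\label{SV}
\partial_th+\dv(hv)=0,\qquad L_vv+\nabla(h+b)=0,\qquad L_v=\partial_t+v\cdot\nabla.
\end{equation}
At the next order one finds the Green-Naghdi equations \cite{GN}
\begin{equation}\label{GN}
\partial_th+\dv(hv)=0,\qquad L_vv+\nabla(h+b)+\ep^2\mathcal G=0,
\end{equation}
where
\begin{gather*}
\mathcal G=\gamma_0\nabla(h+b)+\frac h2\nabla\gamma_0+\gamma_1h\nabla\Bigl(h+\frac b2\Bigr)+\frac{h^2}3\nabla\gamma_1,\\
\gamma_0=L_v^2b,\qquad\gamma_1=(\dv v)^2-L_v\dv v.
\end{gather*}

The derivation of these models from the water wave equations has a long history. Analytic data were treated in \cite{Ov,KN}, and Sobolev data in \cite{Li,AL,Ig}. The errors are $O(\ep^2)$ for \eqref{SV} and $O(\ep^4)$ for \eqref{GN}. Flows with vorticity were considered in \cite{CL2}, and viscous films in \cite{BN}. All these works concern smooth solutions whose depth is bounded below by a positive constant; see the survey \cite{La}.

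That assumption excludes a main use of the models, namely the computation of run-up on beaches and of flooding, which goes back to \cite{Ri,CG}. The models themselves are known to be well posed with a shoreline. For $b=0$, system \eqref{SV} is the isentropic Euler system with exponent $2$ and a physical vacuum boundary \cite{CS,JM,IT}. For $d=1$, both \eqref{SV} and \eqref{GN} were treated with topography by Lannes and M\'etivier \cite{LM}. For water waves the shoreline is a moving corner. There are a priori estimates \cite{dP}, and local existence results such as \cite{MW}, but we know of no bounds uniform in $\ep$. To our knowledge, neither model has been derived from the Euler or the Navier-Stokes equations when the depth vanishes.

Our first aim is to give this derivation. We show that every weak solution of \eqref{NS}-\eqref{BC} which starts close to a regular solution of the model stays close to it on the whole time interval of regularity. Apart from the initial error, the distance is of order
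\[
\ep^\kappa+\Bigl(\frac{\nu(1+\alpha)+\delta}{\ep}\Bigr)^{1/2},
\]
with $\kappa=2$ for \eqref{SV} and $\kappa=4$ for \eqref{GN}. For $\nu>0$, weak solutions exist for all time. The water surface need not be a graph, and nothing is assumed about the vorticity or the contact angle of the weak solution. The case $\nu=\delta=0$ is allowed and contains classical water waves. The exponent $2$ and the condition $\nu/\ep\to0$ are both optimal.

Our second aim is the dam-break problem, in which a rectangular column of water collapses on a dry bed. The initial depth is discontinuous, so the flow is not a long wave at small times. We prove that planar weak solutions nevertheless converge to Ritter's solution \cite{Ri} and to its continuation for all times. The condition is that the Reynolds number tends to infinity no faster than $\ep^{-a}$, for some $a<1/3$.

The strategy comes from Ferreira, Planas and Villamizar-Roa \cite{FPV}. They constructed weak solutions with vacuum and Navier friction. They then obtained the inviscid limit, for densities bounded away from zero, by comparing these solutions with a smooth Euler flow through the energy inequality. As in \cite{IP}, the point is that Navier's condition admits test fields which slip along the boundary. Here the comparison field is built from $(h,v)$, so no smooth water wave is needed.

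Since the limiting density is discontinuous, the $L^2$ distance between densities used in \cite{FPV} has to be replaced. We weight the misplaced volume of water by an approximate pressure, continued with negative values into the air and over dry land. Related weighted distances between interfaces occur in Fischer and Hensel \cite{FH} and in Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. Relative energies were used for hydrostatic limits by Brenier \cite{Br}. Transport equations for the shear in long waves appear in Castro and Lannes \cite{CL1}, and the favorable sign of rarefaction waves in DiPerna \cite{Di}.

Section \ref{weak} recalls weak solutions and proves the relative energy inequality (Proposition \ref{rei}). Section \ref{shallow} contains the shallow water limit (Theorem \ref{main} and Corollary \ref{rest}). The dam-break problem is treated in Section \ref{dam} (Theorem \ref{ritter}). We make no claim about solutions of \eqref{SV} with shocks, nor about the existence of classical water waves with a shoreline.

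As for notation, $\|\cdot\|_p$ is the norm of $L^p(\X)$, and $f_\pm=\max\{\pm f,0\}$. The horizontal and vertical parts of a vector $V$ are $V^x$ and $V^z$, and $L_V=\partial_t+V\cdot\nabla$. The space $H^1_\sigma(\Omega)$ consists of the divergence free $H^1$ fields tangent to $\partial\Omega$, and
\[
\mathcal B(u,\varphi)=2\int_\Omega D(u):D(\varphi)+2\alpha\int_{\partial\Omega}u\cdot\varphi.
\]

\section{Weak solutions and relative energy}\label{weak}

We use a definition which covers viscous and inviscid flows together. Terms with the factor $\nu$ are omitted when $\nu=0$. The data satisfy $0\le\theta_0\le1$ and $\sqrt{\rho_0}\,u_0\in L^2(\Omega)$.

\begin{definition}\label{defweak}
Let $\nu\ge0$. A pair $(\theta,u)$ is a weak solution of \eqref{NS}-\eqref{BC} if the following conditions hold, the last three for a.e. $t\in(0,T)$.
\begin{enumerate}
\item[i)] $0\le\theta\le1$ and $\sqrt\rho\,u\in L^\infty(0,T;L^2(\Omega))$. If $\nu>0$, then $u\in L^2(0,T;H^1_\sigma(\Omega))$. If $\delta>0$, then $u(t)$ is orthogonal in $L^2(\Omega)$ to gradients for a.e. $t$.
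\item[ii)] For $\psi\in C^1([0,T]\times\overline\Omega)$,
\begin{equation}\label{mass}
\Bigl[\int_\Omega\theta\psi\Bigr]_0^t=\int_0^t\!\!\int_\Omega\theta(\partial_t\psi+u\cdot\nabla\psi).
\end{equation}
\item[iii)] For $\varphi\in C^1([0,T]\times\overline\Omega)$, divergence free and tangent to $\partial\Omega$,
\begin{equation}\label{mom}
\Bigl[\int_\Omega\rho u\cdot\varphi\Bigr]_0^t+\nu\int_0^t\mathcal B(u,\varphi)=\int_0^t\!\!\int_\Omega\Bigl(\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\frac{\rho\varphi^z}\ep\Bigr).
\end{equation}
\item[iv)] The energy inequality holds:
\begin{equation}\label{energy}
\Bigl[\frac12\int_\Omega\rho|u|^2\Bigr]_0^t+\nu\int_0^t\mathcal B(u,u)\le-\frac1\ep\int_0^t\!\!\int_\Omega\rho u^z.
\end{equation}
\end{enumerate}
In the brackets, the value at time $0$ is computed from $(\theta_0,u_0)$.
\end{definition}

For $\nu=\delta=0$, only the values of $u$ in the water matter. Consider a classical solution of the free surface Euler equations, and let $\theta$ be the indicator function of the water. The pressure vanishes on the free surface and $\varphi\cdot n=0$ on the wetted wall. Hence the pressure drops out of \eqref{mom}, and $(\theta,u)$ is a weak solution. For $\nu>0$ there is global existence.

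\begin{theorem}[{\cite{FPV}}]\label{exist}
Let $\Omega\subset\R^3$ be a smooth bounded domain, $\nu>0$ and $\alpha\ge0$. For all data as above and all $T>0$, problem \eqref{NS}-\eqref{BC} has a weak solution.
\end{theorem}

\begin{remark}
This is the existence theorem of \cite{FPV} with $p=\infty$. The continuity equation is stated there in the sense of distributions. Since $u\in L^2(0,T;H^1_\sigma(\Omega))$, it extends to the test functions in \eqref{mass}, and renormalization gives $\delta\le\rho\le1$ (see \cite{Lions}). The construction also works in planar and in horizontally periodic domains. The estimates below do not depend on how a solution was constructed.
\end{remark}

We now compare a weak solution with a velocity $V$ and a pressure $P$. The set $\{P>0\}$ plays the role of the water region.

\begin{proposition}\label{rei}
Let $(\theta,u)$ be a weak solution. Let $V,P\in C^1([0,T]\times\overline\Omega)$, with $V$ divergence free and tangent to $\partial\Omega$. Put $w=u-V$, $\mathcal R=L_VV+\nabla P+\ep^{-1}\mathbf e_z$ and
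\[
\mathcal E=\int_\Omega\Bigl(\frac12\rho|w|^2+(1-\delta)(P_+-\theta P)\Bigr).
\]
Then, for a.e. $t\in(0,T)$,
\begin{multline}\label{REI}
\mathcal E(t)+\frac\nu2\int_0^t\mathcal B(w,w)\le\mathcal E(0)+\frac\nu2\int_0^t\mathcal B(V,V)-\int_0^t\!\!\int_\Omega\rho w\cdot(w\cdot\nabla V)\\
-\delta\int_0^t\!\!\int_\Omega w\cdot L_VV+(1-\delta)\int_0^t\!\!\int_\Omega\Bigl((\mathbf 1_{\{P>0\}}-\theta)L_VP-\theta w\cdot\mathcal R\Bigr).
\end{multline}
\end{proposition}

\begin{proof}
By i), identity \eqref{mass} also holds with $\rho$ in place of $\theta$. We use it with $\psi=|V|^2/2$, add \eqref{energy}, and subtract \eqref{mom} with $\varphi=V$. This gives
\[
\Bigl[\frac12\int_\Omega\rho|w|^2\Bigr]_0^t+\nu\int_0^t\mathcal B(u,w)\le-\int_0^t\!\!\int_\Omega\rho w\cdot\bigl(w\cdot\nabla V+L_VV+\ep^{-1}\mathbf e_z\bigr).
\]
The form $\mathcal B$ is symmetric and nonnegative, so $\mathcal B(u,w)\ge\frac12\mathcal B(w,w)-\frac12\mathcal B(V,V)$. In the last two terms on the right we write $\rho=\delta+(1-\delta)\theta$. We have $\delta\int_\Omega w\cdot\mathbf e_z=0$, because $\mathbf e_z$ is a gradient. In the part containing $\theta$ we substitute $L_VV+\ep^{-1}\mathbf e_z=\mathcal R-\nabla P$. By \eqref{mass},
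\[
\int_0^t\!\!\int_\Omega\theta w\cdot\nabla P=\Bigl[\int_\Omega\theta P\Bigr]_0^t-\int_0^t\!\!\int_\Omega\theta L_VP.
\]
Finally $\int_\Omega V\cdot\nabla P_+=0$, and therefore
\[
\Bigl[\int_\Omega P_+\Bigr]_0^t=\int_0^t\!\!\int_\Omega\mathbf 1_{\{P>0\}}L_VP.
\]
Together these relations give \eqref{REI}.
\end{proof}

\section{Shallow water limit}\label{shallow}

It is convenient to continue $h$ by negative values over dry land, so that the actual depth is $h_+$. To treat both models together, we let $\kappa\in\{2,4\}$ and define the residuals
\[
k=\partial_th+\dv(hv),\qquad
r=\begin{cases}L_vv+\nabla(h+b)&\text{if }\kappa=2,\\ L_vv+\nabla(h+b)+\ep^2\mathcal G&\text{if }\kappa=4.\end{cases}
\]

\begin{definition}\label{defreg}
A pair $(h,v)$ on $[0,T]\times\X$ is a regular solution of order $\kappa$, with constant $M$, if:
\begin{enumerate}
\item[i)] $b$, $h$ and $v$ are bounded by $M$ in $C^3$ when $\kappa=2$, and in $C^6$ when $\kappa=4$;
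\item[ii)] $h=-1$ and $v=0$ for $x\notin K$;
\item[iii)] $|k|\le M(h_-+\ep^\kappa)$ and $|r|\le M(\sqrt{h_-}+\ep^\kappa)$.
\end{enumerate}
\end{definition}

In the wet region, iii) says that \eqref{SV} or \eqref{GN} holds up to the precision of the model. In particular, the definition covers the variants of \eqref{GN} which differ from it by $O(\ep^4)$.

We first check that the usual solutions of the shoreline problem are of this type. Let $O\subset[0,T]\times\X$ be relatively open, with smooth lateral boundary, and with closure lying over the interior of $K$. A solution $(h,v)\in C^\infty(\overline O)$ of \eqref{SV} has a \emph{transversal shoreline} if $h>0$ in $O$, while $h=0$ and $\nabla h\ne0$ on the lateral boundary. This is the boundary behavior studied in \cite{CS,JM,IT,LM}. Thacker's oscillations in a parabolic basin \cite{Th} are examples for every $T$.

\begin{proposition}\label{corrector}
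Let $(h,v)$ be a smooth solution of \eqref{SV} with a transversal shoreline.
\begin{enumerate}
\item[a)] It extends to a regular solution of order $2$ with $\{h>0\}=O$.
\item[b)] Suppose that $v(0)$ is curl free, which is no restriction if $d=1$. Then there are smooth $h_1,v_1$, independent of $\ep$ and vanishing at $t=0$, such that $(h+\ep^2h_1,v+\ep^2v_1)$ is a regular solution of order $4$.
\end{enumerate}
In both cases $M$ is independent of $\ep\in(0,1]$.
\end{proposition}

Part b) uses the following regularity theorem for degenerate elliptic operators.

\begin{lemma}[Baouendi and Goulaouic \cite{BG}]\label{BG}
Let $O_0$ be a smooth bounded domain. Let $h_0\in C^\infty(\overline{O_0})$ be positive in $O_0$, with $h_0=0$ and $\nabla h_0\neq0$ on $\partial O_0$. Let $\mathsf A$ be a smooth, symmetric, positive definite matrix field on $\overline{O_0}$, and let $\mathcal V=\{\phi\in L^2:\sqrt{h_0}\,\nabla\phi\in L^2\}$. If $\phi\in\mathcal V$ and $\dv(h_0\mathsf A\nabla\phi)\in H^l$ for an integer $l\ge0$, then $\phi\in H^{l+1}$ and $h_0\phi\in H^{l+2}$, with the corresponding estimate.
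\end{lemma}

\begin{proof}[Proof of Proposition \ref{corrector}]
a) Extend $(h,v)$ smoothly to a small neighborhood of $\overline O$. Outside $O$, the function $-h$ is there comparable to the distance to $O$. Take a cutoff $0\le\psi\le1$ supported in this neighborhood and equal to $1$ near $\overline O$, and replace $(h,v)$ by $(\psi h-(1-\psi),\psi v)$. Then $h_-\ge c\min\{1,\operatorname{dist}(\cdot,O)\}$. Hence
\begin{equation}\label{flat}
|F|\le C\|F\|_{C^2}\,h_-^2\quad\text{whenever }F=0\text{ on }O.
\end{equation}
This applies to $k$ and $r$, and proves a).

b) Since $L_vh=-h\dv v$, the flow $X(t,\cdot)$ of $v$ maps the initial wet region $O_0$ onto the wet region at time $t$. By the vorticity equation, $\nabla v$ remains symmetric in $O$. We solve in $O$, with zero initial data, the linear system
\begin{equation}\label{lin}
L_vh_1+h_1\dv v+\dv(hv_1)=0,\qquad L_vv_1+v_1\cdot\nabla v+\nabla h_1=-\mathcal G.
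\end{equation}
Let $g\in C^\infty(\overline O)$ solve $L_vg+g\cdot\nabla v=-\mathcal G$ with $g(0)=0$, and put $v_1=\nabla\phi+g$, $h_1=-L_v\phi$. The second equation in \eqref{lin} then holds, by the symmetry of $\nabla v$. In Lagrangian coordinates the first one becomes
\begin{equation}\label{wave}
\partial_t(J\partial_t\phi)-\dv(h_0\mathsf A\nabla\phi)=J\,(\dv(hg))\circ X,\qquad\phi(0)=\partial_t\phi(0)=0.
\end{equation}
Here $J=\det\nabla X$, $\mathsf A=(\nabla X)^{-1}(\nabla X)^{-T}$ and $h_0=h(0)=J\,h\circ X$.

We solve \eqref{wave} in $\mathcal V$ by Galerkin's method. The initial time derivatives computed from \eqref{wave} belong to $C^\infty(\overline{O_0})$. They produce no boundary terms, because $h_0=0$ on $\partial O_0$. Given $j$, include those of order at most $j+1$ in the Galerkin spaces, so that the approximations have the same initial derivatives. For $i\le j$, differentiate $i$ times in $t$ and test with $\partial_t^{i+1}\phi$. The terms containing time derivatives of $\mathsf A$ are integrated by parts in $t$. Gronwall's lemma then gives $\partial_t^j\phi\in L^\infty(0,T;\mathcal V)$. The energy estimate also gives uniqueness, so this holds for all $j$ with the same $\phi$.

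Suppose that all $\partial_t^j\phi$ are bounded in $H^l$, as is the case for $l=0$. We apply Lemma \ref{BG} to the $j$-th time derivative of \eqref{wave}, for $j=0,1,\dots$ in turn. The commutator terms $\dv(h_0\,\partial_t^i\mathsf A\,\nabla\partial_t^{j-i}\phi)$, $i\ge1$, are bounded in $H^l$ by the conclusion of the lemma for $j-i$. So all $\partial_t^j\phi$ are bounded in $H^{l+1}$. By induction, $h_1,v_1\in C^\infty(\overline O)$.

Write $(h_1,v_1)$ as $t$ times a smooth pair, and extend that pair smoothly with support in $K$. The residuals of order $4$ of $(h+\ep^2h_1,v+\ep^2v_1)$ have the form $F_0+\ep^2F_1+O(\ep^4)$. The smooth functions $F_0,F_1$ vanish on $O$, by \eqref{SV} and \eqref{lin}. We conclude by \eqref{flat}, since $h_-^2\le2(h+\ep^2h_1)_-^2+C\ep^4$.
\end{proof}

Next we associate a velocity field in $\Omega$ with a regular solution. If $\kappa=2$, put $A=B=0$. If $\kappa=4$, let $A,B:[0,T]\times\X\to\R^d$ solve
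\begin{equation}\label{AB}
\begin{aligned}
L_vA+A\cdot\nabla v-(\dv v)A&=\nabla\gamma_0-\gamma_1\nabla b,\\
L_vB+B\cdot\nabla v-2(\dv v)B&=\tfrac12\nabla\gamma_1.
\end{aligned}
\end{equation}
The initial values $A_0,B_0$ describe the initial shear. They may be any fields supported in $K$ and bounded by $M$ in $C^3$. By the method of characteristics, $A$ and $B$ are supported in $K$ and bounded in $C^3([0,T]\times\X)$.

Fix $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ on $[-\frac12,\frac12]$. With $y=z-\ep b(x)$, define on $[0,T]\times\X\times\R$
\begin{equation}\label{V}
\begin{gathered}
\Phi=\eta(z)\Bigl(yv+\frac\ep2y(y-\ep h)A+\frac13y(y^2-\ep^2h^2)B\Bigr),\\
V=(\partial_z\Phi,-\dv_x\Phi).
\end{gathered}
\end{equation}
For $\kappa=2$ and $|z|\le\frac12$, this is the columnar flow $V=(v,\ \ep v\cdot\nabla b-y\dv v)$. Finally, put
\[
\zeta=h+b,\qquad s=\zeta-\frac z\ep,\qquad\chi=\mathbf 1_{\{s>0\}}.
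\]
In $\Omega$, the function $\chi$ is the indicator of the water region predicted by the model. We measure the error by
\begin{equation}\label{e}
e(t)=\frac1\ep\int_\Omega\Bigl(\rho|u-V|^2+|\theta-\chi|\,|s|\Bigr).
\end{equation}
The factor $1/\ep$ compensates for the small volume of the layer.

\begin{theorem}\label{main}
Let $\kappa\in\{2,4\}$. There are $C,\ep_0>0$, depending only on $M$, $K$ and $T$, with the following property. Let $\ep\le\ep_0$, $\nu\ge0$, $\alpha\ge0$ and $\delta\in[0,\frac12]$, and let $\Omega$ satisfy \eqref{container}. Let $(h,v)$ be a regular solution of order $\kappa$ with constant $M$. Then every weak solution of \eqref{NS}-\eqref{BC} satisfies, for a.e. $t\in(0,T)$,
\begin{equation}\label{est1}
e(t)\le C\Bigl(e(0)+\ep^{2\kappa}+\frac{\nu(1+\alpha)+\delta}\ep\Bigr)
\end{equation}
and
\begin{equation}\label{est2}
\|H_\ep-h_+\|_2+\|Q_\ep-h_+v\|_1+\frac1\ep\int_\Omega|\theta-\chi|\le C\bigl(\sqrt{e(t)}+e(t)\bigr).
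\end{equation}
\end{theorem}

The data $\theta_0=\chi(0)$, $u_0=V(0)$ give $e(0)=0$. For water released from rest, the conclusion can be stated without reference to $V$.

\begin{corollary}\label{rest}
Let $(h,v)$ be a smooth solution of \eqref{SV} with a transversal shoreline and $v(0)=0$. Extend it, and define $(h_1,v_1)$, as in Proposition \ref{corrector}. Let $u_0=0$, let $\theta_0$ be the indicator function of $\{\ep b<z<\ep(b+h(0))\}$, and suppose that $\omega=(\nu(1+\alpha)+\delta)/\ep\le1$. Then, for small $\ep$, every weak solution satisfies, for a.e. $t\in(0,T)$,
\[
\|H_\ep-h_+\|_2+\|Q_\ep-h_+v\|_1\le C(\ep^2+\sqrt\omega).
\]
If $(h,v)$ is replaced on the left by $(h+\ep^2h_1,v+\ep^2v_1)$, the bound becomes $C(\ep^4+\sqrt\omega)$.
\end{corollary}

\begin{proof}
Take $A_0=B_0=0$. In both cases $\theta_0=\chi(0)$, and $V(0)$ vanishes in the water. Hence $e(0)\le C\delta/\ep$, and Theorem \ref{main} applies.
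\end{proof}

\begin{remark}
The functional $e$ also controls flooding. By \eqref{hs} below, $\int H_\ep h_-\,dx\le e$. So for a transversal shoreline, the integral of $H_\ep$ over the points lying at least a distance $\varrho\le1$ inland is at most $Ce/\varrho$.
\end{remark}

\begin{remark}
The order $\ep^2$ cannot be improved. In Corollary \ref{rest} with $\omega\le\ep^8$, we have $Q_\ep-hv=\ep^2(h_1v+hv_1)+O(\ep^4)$ in $L^1$ on compact subsets of the wet region. By \eqref{lin}, $h_1v+hv_1=-t(h\mathcal G)(0)+O(t^2)$. Now take $b=0$ and the spreading cap
\[
h=l^{-d}\bigl(1-|x|^2/l^2\bigr),\qquad v=xl'/l,
\]
where $l''=2l^{-d-1}$, $l(0)=1$ and $l'(0)=0$. Then $\mathcal G(0)=4d\,x\,h(0)\not\equiv0$.

The condition $\nu/\ep\to0$ cannot be dropped either. Take the same example, with $\delta=0$ and with $\Omega$ and $\alpha>0$ fixed, and suppose that $\esssup e\to0$. Then the total energy divided by $\ep$ tends to $\frac12\int(h_+|v|^2+h_+^2)$, which is constant in time. By \eqref{energy}, $\frac\nu\ep\int_0^T\mathcal B(u,u)\to0$. If $\nu\ge c\ep$, Korn's inequality gives $u\to0$ in $L^2(0,T;H^1(\Omega))$. Hence $\ep^{-1}\int_0^T\!\int_\Omega\chi|u|^2\to0$, which forces $h_+v=0$, a contradiction.
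\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Constants depend only on $M$, $K$ and $T$. We take $\ep_0$ so small that $\ep|b|\le\frac14$ and $\ep|\zeta|\le\frac14$. In $\Omega$ we have $0<y=\ep(h-s)$, and therefore
\begin{equation}\label{hs}
h_-\le s_-,\qquad y\le\ep(M+s_-),\qquad\theta s_-\le|\theta-\chi|\,|s|.
\end{equation}

\textbf{Step 1: The velocity.} The field $\Phi$ is bounded in $C^3$ and supported in $K\times(-1,1)$. So $V$ is bounded in $C^2$, is supported in the same set, and is divergence free. Since $\Phi=0$ on $z=\ep b$, we have $V^z=\ep V^x\cdot\nabla b$ there. By \eqref{container}, $V$ vanishes on the rest of $\partial\Omega$. Thus $V$ is tangent to $\partial\Omega$, and
\begin{equation}\label{BV}
\mathcal B(V,V)\le C(1+\alpha).
\end{equation}
We also have the identity
\begin{equation}\label{flux}
\Phi(t,x,\ep\zeta(t,x))=\ep hv.
\end{equation}
Its divergence gives $\ep V^x\cdot\nabla\zeta-V^z=\ep\dv(hv)$ on $z=\ep\zeta$. Consequently
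\[
L_Vs=\partial_th+V^x\cdot\nabla\zeta-\ep^{-1}V^z
\]
equals $k$ on $z=\ep\zeta$. The $z$-derivative of $L_Vs$ is bounded by $C/\ep$, and $|z-\ep\zeta|=\ep|s|$. Hence
\begin{equation}\label{kin}
|L_Vs-k|\le C|s|.
\end{equation}

\textbf{Step 2: Depth and discharge.} Let $\ell(t,x)=\ep^{-1}\int|\theta-\chi|\,dz$. A function $0\le f\le1$ on $\R$ satisfies $(\int f\,ds)^2\le4\int f|s|\,ds$. Applying this on each vertical line, we get $\|\ell\|_2^2\le4e$. For $x\notin K$ we have $|s|\ge1$ in $\Omega$. Therefore
\begin{equation}\label{ell}
\|\ell\|_1\le C\sqrt e+e,\qquad\frac1\ep\int_\Omega\theta\le C(1+e).
\end{equation}
On vertical sections of $\Omega$ we have $\int\chi\,dz=\ep h_+$ and, by \eqref{flux}, $\int\chi V^x\,dz=\ep h_+v$. So $|H_\ep-h_+|\le\ell$, and
\[
|Q_\ep-h_+v|\le\frac1\ep\int\theta|u-V|\,dz+C\ell.
\]
Since $\theta\le\rho$, the Cauchy-Schwarz inequality and \eqref{ell} give \eqref{est2}.

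\textbf{Step 3: The pressure.} The vertical acceleration $a=L_VV^z$ is bounded in $C^1$ and vanishes for $|z|\ge1$. Define
\[
P=s+q,\qquad q=\int_z^{\ep\zeta}a(t,x,z')\,dz'.
\]
Over dry land the level $\ep\zeta$ lies below the bottom, where $a$ is still defined by \eqref{V}. We can write
\begin{equation}\label{P}
P=\lambda s,\qquad\lambda=1+\ep\int_0^1a\bigl(t,x,\ep\zeta+\tau(z-\ep\zeta)\bigr)d\tau,\qquad\|\lambda-1\|_{C^1}\le C\ep.
\end{equation}
For small $\ep_0$ we have $\frac12\le\lambda\le2$. Then $\mathbf 1_{\{P>0\}}=\chi$ and $P_+-\theta P=\lambda|\theta-\chi||s|$, so that
\begin{equation}\label{equiv}
\tfrac14e\le\ep^{-1}\mathcal E\le2e.
\end{equation}
Moreover, \eqref{kin} and \eqref{P} give
\begin{equation}\label{LP}
|L_VP|\le2|k|+C|s|.
\end{equation}

\textbf{Step 4: The residual.} By the choice of $q$, we have $\mathcal R^z=0$. The horizontal part is $\mathcal R^x=L_VV^x+\nabla\zeta+\nabla_xq$. We claim that
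\begin{equation}\label{res}
|\mathcal R^x-r|\le C\ep^2|k|+C\min\{1,\ep+|y|\}^\kappa.
\end{equation}
Both $\mathcal R^x$ and $r$ are bounded, so it suffices to consider $|z|\le\frac12$, where $\eta=1$.

In this region we use the coordinates $(t,x,y)$. All quantities are polynomials in $(y,\ep)$ whose coefficients are bounded functions of $(t,x)$. We write $O_j$ for such a polynomial with no terms of degree less than $j$. Put
\[
Y_1=\ep\Bigl(y-\frac{\ep h}2\Bigr),\qquad Y_2=y^2-\frac{\ep^2h^2}3.
\]
Then $V^x=v+Y_1A+Y_2B$, and
\[
L_Vy=-\int_0^y\dv V^x\,dy'=-y\dv v+O_3,\qquad V^z=\ep L_vb-y\dv v+O_3.
\]
Thus $L_V$ is the sum of $L_0=L_v-y(\dv v)\partial_y$, which preserves the degree, and an operator which raises it by two. It follows that $a=\ep\gamma_0+y\gamma_1+O_3$, and
\[
q=\ep\gamma_0(\ep h-y)+\frac{\gamma_1}2(\ep^2h^2-y^2)+O_4.
\]
The horizontal gradient at fixed $z$ is $\nabla-\ep\nabla b\,\partial_y$, which also preserves the degree. Applying it to $q$, and expressing $\ep y$ and $y^2$ through $Y_1$ and $Y_2$, we find
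\begin{equation}\label{gradq}
\nabla_xq=\ep^2\mathcal G+Y_1(\gamma_1\nabla b-\nabla\gamma_0)-\tfrac12Y_2\nabla\gamma_1+O_4.
\end{equation}
If $\kappa=2$, then $L_VV^x=L_vv$, and \eqref{res} follows. If $\kappa=4$, we use $L_vh=k-h\dv v$ to compute
\[
L_0Y_1=-(\dv v)Y_1-\tfrac12\ep^2k,\qquad L_0Y_2=-2(\dv v)Y_2-\tfrac23\ep^2hk.
\]
Therefore
\begin{align*}
L_VV^x={}&L_vv+Y_1\bigl(L_vA+A\cdot\nabla v-(\dv v)A\bigr)\\
&+Y_2\bigl(L_vB+B\cdot\nabla v-2(\dv v)B\bigr)-\ep^2k\bigl(\tfrac12A+\tfrac23hB\bigr)+O_4.
\end{align*}
When we add \eqref{gradq}, the terms in $Y_1$ and $Y_2$ cancel by \eqref{AB}. The coefficients of the remainders contain at most three derivatives of $b$, $h$, $v$, $A$ and $B$, so they are bounded. This proves \eqref{res}. Note that we never divided by $h$.

\textbf{Step 5: Gronwall argument.} We divide \eqref{REI} by $\ep$ and estimate the integrands on the right. By Step 1 and $\delta\le\rho$,
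\[
\frac1\ep\Bigl|\int_\Omega\rho w\cdot(w\cdot\nabla V)\Bigr|+\frac\delta\ep\Bigl|\int_\Omega w\cdot L_VV\Bigr|\le Ce+\frac{C\delta}\ep.
\]
By \eqref{LP}, Definition \ref{defreg}, \eqref{hs} and \eqref{ell},
\[
\frac1\ep\int_\Omega|\chi-\theta|\,|L_VP|\le Ce+C\ep^\kappa\|\ell\|_1\le C(e+\ep^{2\kappa}).
\]
The second inequality in \eqref{hs} yields, in $\Omega$,
\begin{equation}\label{height}
\min\{1,\ep+y\}^{2\kappa}\le C(\ep^{2\kappa}+\ep s_-).
\end{equation}
With \eqref{res} and Definition \ref{defreg}, this gives $|\mathcal R|^2\le C(s_-+\ep^{2\kappa})$ in $\Omega$. Hence, by \eqref{hs} and \eqref{ell},
\[
\frac1\ep\int_\Omega\theta|w||\mathcal R|\le\frac1\ep\int_\Omega\theta\bigl(|w|^2+|\mathcal R|^2\bigr)\le C(e+\ep^{2\kappa}).
\]
Using also \eqref{BV} and \eqref{equiv}, we arrive at
\[
e(t)\le Ce(0)+C\int_0^te+C\Bigl(\ep^{2\kappa}+\frac{\nu(1+\alpha)+\delta}\ep\Bigr).
\]
Gronwall's lemma gives \eqref{est1}.
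\end{proof}

\section{Dam-break limit}\label{dam}

In this section $\X=\R$, $b=0$ and $\delta=0$. The water is initially at rest in a rectangle:
\begin{equation}\label{damdata}
\theta_0=\mathbf 1_{(-1,1)\times(0,\ep)},\qquad u_0=0.
\end{equation}
For $0<t<1$, the corresponding solution of \eqref{SV} consists of two of Ritter's waves \cite{Ri}:
\begin{equation}\label{fan}
\begin{gathered}
h=\frac{(2-\xi)^2}9,\qquad v=\frac23(1+\xi)\operatorname{sgn}x,\\
\xi=\max\Bigl\{-1,\min\Bigl\{2,\frac{|x|-1}t\Bigr\}\Bigr\}.
\end{gathered}
\end{equation}
For $t>1$ the two waves interact; see \cite{Ho}. Since $\partial_xv=2/(3t)$ in the fans, Theorem \ref{main} does not apply.

The horizontal stretching has a favorable sign in \eqref{REI} for the horizontal kinetic energy and for the potential energy. By incompressibility it has the wrong sign for the vertical kinetic energy. We absorb this last contribution into the viscous dissipation. This is the reason for the lower bound on $\nu$ below, and we do not know whether that bound can be removed.

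\begin{theorem}\label{ritter}
There is a bounded, locally Lipschitz solution $(h,v)$ of \eqref{SV} on $(0,\infty)\times\R$, with $h\ge0$ and given by \eqref{fan} for $t<1$, which has the following property. Fix $T>0$, $\alpha\ge0$ and $\beta\in(1,\frac43)$. Fix a container $\Omega$ satisfying \eqref{container} with $K=[-2T-4,2T+4]$. Suppose that
\[
\nu\ge\ep^\beta\qquad\text{and}\qquad\nu/\ep\to0\quad\text{as }\ep\to0.
\]
Then every family of weak solutions of \eqref{NS}-\eqref{BC} with data \eqref{damdata} satisfies
\[
\esssup_{0<t<T}\bigl(\|H_\ep-h\|_2+\|Q_\ep-hv\|_1\bigr)\to0\quad\text{as }\ep\to0.
\]
\end{theorem}

\begin{proof}
\textbf{Step 1: Smooth expanding solutions.} Let $\Lambda$ be smooth and nondecreasing, with $\Lambda=0$ on $(-\infty,0]$ and $\Lambda=1$ on $[1,\infty)$. For $\sigma\in(0,1)$, consider the diagonal system
\begin{equation}\label{RI}
\partial_tI_\pm+\frac{3I_\pm+I_\mp}4\,\partial_xI_\pm=0,\qquad I_\pm(0,x)=\pm2\mp4\Lambda\Bigl(\frac{\mp x-1}\sigma\Bigr).
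\end{equation}
Its local smooth solution satisfies $|I_\pm|\le2$. The derivatives $p_\pm=\partial_xI_\pm$ are nonnegative at $t=0$, and obey $\dot p_\pm=-\frac14(3p_\pm+p_\mp)p_\pm$ along the respective characteristics. Hence
\begin{equation}\label{oleinik}
0\le p_\pm\le\min\Bigl\{\sup p_\pm(0),\frac4{3t}\Bigr\},
\end{equation}
and the solution is smooth for all time. The $I_\pm$ are the Riemann invariants of \eqref{SV}, so
\[
h^\sigma=\frac{(I_+-I_-)^2}{16},\qquad v^\sigma=\frac{I_++I_-}2
\]
solve \eqref{SV} on the whole line. We have $0\le h^\sigma\le1$ and $\partial_xv^\sigma\ge0$. For $|x|\ge2+2t$ we have $h^\sigma=0$ and $v^\sigma=2\operatorname{sgn}x$.

The functions $I_\pm$ are bounded and monotone in $x$, and $\|\partial_tI_\pm\|_1\le8$. So along a sequence $\sigma\to0$ they converge in $C([0,T];L^1_{loc})$ for every $T$. Let $(h,v)$ be the limit of $(h^\sigma,v^\sigma)$. By \eqref{oleinik}, it is a locally Lipschitz solution of \eqref{SV} for $t>0$.

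For $t<1$, the solution of \eqref{RI} consists of two simple waves, separated by the state of rest on $|x|\le1-t$. On $x\ge0$ we have $I_+=2$, and $(3I_-+2)/4$ solves Burgers' equation with data increasing from $-1$ to $2$ on $[1,1+\sigma]$. It converges to the function $\xi$ in \eqref{fan}. With the symmetry in $x$, this identifies $(h,v)$ for $t<1$.

\textbf{Step 2: The comparison flow.} On $[0,T]\times\R$ put
\[
\tilde h=h^\sigma-\Lambda(|x|-2t-2)^2,\qquad\tilde v=\bigl(1-\Lambda(|x|-2T-3)\bigr)v^\sigma.
\]
Then $\tilde h_+=h^\sigma$ and $\tilde h_+\tilde v=h^\sigma v^\sigma$. The residuals of order $2$ of $(\tilde h,\tilde v)$ vanish for $|x|\le2t+2$. For $2t+2\le|x|\le2T+3$ they are $k=0$ and $r=\partial_x\tilde h$. For $|x|\ge2T+3$ they are bounded, and $\tilde h=-1$. Thus
\begin{equation}\label{uniform}
|k|\le C\tilde h_-,\qquad|r|^2\le C\tilde h_-,\qquad\partial_x\tilde v\ge-C.
\end{equation}
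From now on $C$ is independent of $\sigma$ and $\ep$, while $C_\sigma$ may depend on $\sigma$.

The pair $(\tilde h,\tilde v)$ is a regular solution of order $2$ with constant $C_\sigma$. Let $V,P,s,\chi,e$ be associated with it as in Section \ref{shallow}. We fix $\sigma$ and take $\ep$ small depending on $\sigma$. At $t=0$ we have $\tilde h=1$ and $\tilde v=0$ on $[-1,1]$, so
\begin{equation}\label{e0}
e(0)=\frac12\int_{1<|x|<1+\sigma}h^\sigma(0,x)^2\,dx\le\sigma.
\end{equation}

\textbf{Step 3: The convective term.} By \eqref{mass} with $\psi=1$ and $\psi=z$, and by \eqref{energy},
\[
\int_\Omega\theta=2\ep,\qquad\int_\Omega\theta z\le\int_\Omega\theta_0z=\ep^2.
\]
Let $z_*=\ep^{2/3}$. The volume of water above the level $z_*$ is then at most $\ep^{4/3}$. Choose $p<\infty$ with $\beta'=\frac43(1-\frac2p)>\beta$. H\"older's inequality and the planar Sobolev embedding give
\[
\int_{\Omega\cap\{z>z_*\}}\theta|w|^2|\nabla V|\le C_\sigma\ep^{\beta'}\|w\|_{L^p(\Omega)}^2\le C_\sigma\ep^{\beta'}\|w\|^2_{H^1(\Omega)}.
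\]
Below $z_*$ we have $V=(\tilde v,-z\partial_x\tilde v)$. So, by \eqref{uniform},
\begin{align*}
-\theta w\cdot(w\cdot\nabla V)&=\theta\bigl(-\partial_x\tilde v\,|w^x|^2+z\,\partial_x^2\tilde v\,w^xw^z+\partial_x\tilde v\,|w^z|^2\bigr)\\
&\le(C+C_\sigma z_*)\theta|w|^2+C_\sigma\mathbf 1_K(x)|w^z|^2.
\end{align*}
Since $w^z=0$ on the bottom, Poincar\'e's inequality yields
\[
\int_{K\times(0,z_*)}|w^z|^2\le\ep^{4/3}\|w\|^2_{H^1(\Omega)}.
\]

A rigid motion tangent to the flat part of $\partial\Omega$ is a horizontal translation. It is tangent to all of $\partial\Omega$ only if it vanishes. Hence Korn's inequality takes the form $\|w\|_{H^1(\Omega)}^2\le C\mathcal B(w,w)$. As $\ep^{\beta'}/\nu\to0$, we obtain for small $\ep$
\begin{equation}\label{conv}
-\frac1\ep\int_\Omega\theta w\cdot(w\cdot\nabla V)\le Ce+\frac\nu{2\ep}\mathcal B(w,w).
\end{equation}

\textbf{Step 4: The remaining terms.} For $z\le\frac12$ we have $L_Vs=k-s\,\partial_x\tilde v$. Since $(\chi-\theta)s=|\chi-\theta||s|$, it follows from \eqref{uniform} and \eqref{hs} that
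\[
(\chi-\theta)L_Vs\le C|\chi-\theta|\,|s|.
\]
For $z>\frac12$ we have $\chi=0$, $|s|\ge1/(4\ep)$ and $V^z=-\eta z\,\partial_x\tilde v\le C$. Therefore
\[
(\chi-\theta)L_Vs=\theta\bigl(\ep^{-1}V^z-\partial_t\tilde h-V^x\partial_x\tilde h\bigr)\le(C+C_\sigma\ep)\theta|s|.
\]
Now $L_VP=\lambda L_Vs+sL_V\lambda$, and by \eqref{P} we have $\frac12\le\lambda\le2$ and $|L_V\lambda|\le C_\sigma\ep$. Thus, for small $\ep$,
\begin{equation}\label{pot}
\frac1\ep\int_\Omega(\chi-\theta)L_VP\le Ce.
\end{equation}
Finally, \eqref{res}, \eqref{height} and \eqref{uniform} give $|\mathcal R|^2\le Cs_-+C_\sigma(\ep^4+\ep s_-)$ in $\Omega$. Hence
\begin{equation}\label{rem}
\frac1\ep\int_\Omega\theta|w||\mathcal R|\le Ce+C_\sigma\ep^4.
\end{equation}

\textbf{Step 5: Passage to the limit.} We insert \eqref{e0}-\eqref{rem} into \eqref{REI}. The last term in \eqref{conv} is absorbed by the dissipation, and $\mathcal B(V,V)\le C_\sigma$. By \eqref{equiv} and Gronwall's lemma,
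\[
\esssup_{0<t<T}e(t)\le C\sigma+C_\sigma\Bigl(\ep^4+\frac\nu\ep\Bigr).
\]
The constant in \eqref{est2} depends only on $K$ and on upper bounds for $|\tilde h|$ and $|V^x|$, so it is independent of $\sigma$. Consequently
\[
\limsup_{\ep\to0}\ \esssup_{0<t<T}\bigl(\|H_\ep-h^\sigma\|_2+\|Q_\ep-h^\sigma v^\sigma\|_1\bigr)\le C\sqrt\sigma.
\]
The functions $h^\sigma$ and $h^\sigma v^\sigma$ are uniformly bounded and supported in $K$. Along the sequence of Step 1 they therefore converge to $h$ and $hv$ in $C([0,T];L^1\cap L^2)$. Letting $\sigma\to0$ along that sequence proves the theorem.
\end{proof}

\end{document}
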